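\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{cite}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\inte}{\int_{\mathbb{R}}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Tr}{\operatorname{Tr}}
\allowdisplaybreaks[4]

\begin{document}

\title{Stability of One-Dimensional Fermionic Schr\"odinger Systems at the Mass-Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ fermions in $\R$ with the mass-critical nonlinearity, at the coupling given by the sharp Lieb--Thirring constant. We prove that the energy controls the squared distance from the density to a superposition of separated solitons. The constant is independent of $N$ and of the positions and scales of the solitons, and no smallness is assumed. As a consequence, the sharp Lieb--Thirring inequality for the sum of eigenvalues holds with a quadratic remainder, whose order is optimal. We also show that a solution of the time-dependent system which blows up in finite time concentrates an integer number of particles at each of finitely many points.
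\end{abstract}

\section{Introduction}

This paper concerns the energy
\begin{equation}\label{1.1}
\mathcal E(u):=\inte|u'|^2dx-\frac{\pi^2}{4}\inte\rho_u^3\,dx,\qquad \rho_u:=\sum_{i=1}^N|u_i|^2,
\end{equation}
of $N$ fermions on the line, where $u=(u_1,\dots,u_N)$ ranges over
\[
\mathcal A_N:=\Big\{u\in H^1(\R;\C^N):\ \big(\langle u_i,u_j\rangle_{L^2}\big)_{i,j}\le I\Big\}.
\]
The constraint expresses the Pauli principle, and every orthonormal system satisfies it. The energy \eqref{1.1} is the mass-critical endpoint $p=3$, with the coupling placed at the threshold of collapse, of the family of problems
\[
J_N(p):=\inf\Big\{\inte|u'|^2dx-\frac1p\inte\rho_u^p\,dx:\ \langle u_i,u_j\rangle_{L^2}=\delta_{ij}\Big\},\quad 1<p<3.
\]

Gontier, Lewin and Nazar \cite{GLN} conjectured that fermions do not bind when $2\le p<3$: one should have $J_N(p)=NJ_1(p)$, with no minimizer for $N\ge2$. The case $p=2$ was settled in \cite{FGL1}. Chen, Guo, Luo and Wei treated $p$ close to $2$, first for $N=2$ in \cite{CGLW1} and then for each fixed $N$ in \cite{CGLW2}. They also showed that, as $p\nearrow2$, ground states split into bumps which move apart. By duality, the question is tied to the one-dimensional conjecture of Lieb and Thirring \cite{LT}, which has recently been solved. Read and Schulz \cite{RS} proved the sharp inequality for the sum of eigenvalues, which is equivalent to $\mathcal E\ge0$. The remaining exponents were obtained in \cite{OA1}, and the cases of equality were classified in \cite{OA2}.

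These results determine the lowest energy, but they do not say how close a state of low energy is to a collection of independent particles. For one particle, such a stability estimate is due to Carlen, Frank and Lieb \cite{CFL}, in the spirit of Bianchi and Egnell \cite{BE}. For fixed $N$, Frank, Gontier and Lewin \cite{FGL2} gave a qualitative bubble decomposition of optimizing sequences. However, the point of a Lieb--Thirring inequality is that it is uniform in the number of particles. Our purpose is to prove a stability estimate with the same uniformity.

To state it, we recall that the normalized one-particle states of zero energy have the densities
\begin{equation}\label{1.2}
\rho_{a,y}(x):=\frac a\pi\sech\big(a(x-y)\big),\qquad a>0,\ \ y\in\R,
\end{equation}
which we call {\em solitons}. The corresponding potentials are
\[
V_{a,y}(x):=\frac{3\pi^2}{4}\rho_{a,y}^2(x)=\frac34a^2\sech^2\big(a(x-y)\big).
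\]
Any number of solitons, with unrelated scales, can be placed far apart at an arbitrarily small cost in energy. Our first main result says that all states of small energy look like this. We write $H_V:=-\frac{d^2}{dx^2}-V$.

\begin{thm}\label{thm1.1}
There is an absolute constant $C>0$ with the following property. Let $N\ge1$, $u\in\mathcal A_N$ and $\eta>\mathcal E(u)$. Then there exist an integer $0\le k\le CN$, solitons $\rho_j=\rho_{a_j,y_j}$ and disjoint intervals $I_j\supset[y_j-\frac1{3a_j},y_j+\frac1{3a_j}]$, $j=1,\dots,k$, such that:
\begin{enumerate}
\item[(i).] The density satisfies
\begin{equation}\label{1.3}
\sum_{j}\int_{I_j}\big|\rho_u^{3/2}-\rho_j^{3/2}\big|^2dx+\int_{\R\setminus\bigcup_jI_j}\rho_u^3\,dx+\sum_j\int_{\R\setminus I_j}\rho_j^3\,dx\le C\eta
\end{equation}
and
\begin{equation}\label{1.4}
\inte\Big|\rho_u-\sum_j\rho_j\Big|^3dx\le C\eta.
\end{equation}
\item[(ii).] Suppose that $u$ is orthonormal, and let $P$ be the projection onto the span of $u_1,\dots,u_N$. Let $W:=\big(\sum_jV_{a_j,y_j}^{3/2}\big)^{2/3}$, and let $P_W$ be the negative spectral projection of $H_W$. Then
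\begin{equation}\label{1.5}
\big\||H_W|^{1/2}(P-P_W)\big\|_{\rm HS}^2\le C\eta.
\end{equation}
\end{enumerate}
\end{thm}

The last term of \eqref{1.3} shows that the solitons are separated, and \eqref{1.5} controls the state itself in the energy norm. No factor depending on $N$ or on $\inte\rho_u^3\,dx$ appears, so the estimates detect a single imperfect bump among arbitrarily many perfect ones. This should be compared with the multi-bubble estimates for the Sobolev equation \cite{FG,DSW}, where the number of bubbles is fixed and their interaction is assumed to be weak.

The proof of Theorem \ref{thm1.1} uses neither compactness nor linearization around a multi-soliton. It has three steps.

In the first step, we write $\mathcal E(u)$ as the integral of a nonnegative function. The identity used for this is due to Read and Schulz \cite{RS}, who extended an argument of Benguria and Loss \cite{BL} by means of the cumulative mass matrix $A(x)=\int_{-\infty}^xuu^T$. We keep both of its remainder terms.

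The second step is the main new one. We show that these two terms reduce the $N$ orbitals to two scalar functions. More precisely, the mean of $A(x)$ in the direction of $u(x)$ yields a phase $\varphi$ and a local scale $a$ such that
\begin{equation}\label{1.6}
\rho_u=\frac a\pi\sech\varphi,\qquad \varphi'\approx a,\qquad a'\approx0.
\end{equation}
The errors in \eqref{1.6} are bounded pointwise by the remainder, with constants independent of $N$. Exact solutions of \eqref{1.6} are solitons.

In the third step, we place solitons at suitable zeros of $\varphi$ and follow \eqref{1.6} from each of them up to a stopping time. The rest of the density is charged to the remainder.

We next turn to eigenvalues. For $0\le V\in L^{3/2}(\R)$, let $\lambda_i$ be the negative eigenvalues of $H_V$, and set
\[
\mathcal D(V):=L\inte V^{3/2}dx-\sum_i|\lambda_i|,\qquad L:=\frac{4}{3\sqrt3\,\pi}.
\]
The theorem of \cite{RS} states that $\mathcal D(V)\ge0$. Let $\mathcal M$ be the set of all potentials $\big(\sum_{j=1}^kV_{a_j,y_j}^{3/2}\big)^{2/3}$, where $k\ge0$, $a_j>0$ and $y_j\in\R$ are arbitrary.

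\begin{thm}\label{thm1.2}
There is an absolute constant $c>0$ such that every $0\le V\in L^{3/2}(\R)$ satisfies
\begin{equation}\label{1.7}
\mathcal D(V)\ge c\inf_{W\in\mathcal M}\inte\big|V^{3/4}-W^{3/4}\big|^2dx.
\end{equation}
\end{thm}

The quadratic order in \eqref{1.7} cannot be improved, see Lemma \ref{lemA.1}. As a further consequence of Theorem \ref{thm1.1}, we describe the blow-up of the time-dependent system
\begin{equation}\label{1.8}
\mathrm i\,\partial_tu_j=-\partial_x^2u_j-\frac{3\pi^2}4\rho_u^2\,u_j\ \ \text{in}\ \R,\qquad j=1,\dots,N.
\end{equation}
This system is locally well posed in $H^1$, and it conserves $\mathcal E(u)$ and the products $\langle u_i,u_j\rangle_{L^2}$ (cf. \cite{Caz}). For a single equation near the ground state mass, the quantization of the concentrated mass was proved by Merle and Rapha\"el \cite{MR}. The following result allows arbitrarily large total mass.

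\begin{prop}\label{prop1.3}
Let $u\in C([0,T);H^1)$ be a maximal solution of \eqref{1.8} with $u(0)\in\mathcal A_N$, and suppose that $T<\infty$. Then there exist $n\ge1$, points $x_1,\dots,x_n\in\R$, positive integers $k_1,\dots,k_n$ and a function $0\le\rho^*\in L^1(\R)\cap L^3(\R)$ such that
\[
\rho_{u(t)}\rightharpoonup\sum_{i=1}^nk_i\delta_{x_i}+\rho^*\quad\text{weakly as measures, as}\ \ t\nearrow T.
\]
\end{prop}

Our results are limited to the mass-critical exponent, that is, to the sum of eigenvalues. We do not obtain the analogous estimate for $J_N(p)$ with $2\le p<3$, and we do not compute the constants.

The paper is arranged in the following way. Section 2 derives the scalar system \eqref{1.6}, and Section 3 uses it to decompose the density into solitons. In Section 4 we estimate the sum of their tails, and Subsection 4.1 contains the proofs of Theorems \ref{thm1.1} and \ref{thm1.2} and of Proposition \ref{prop1.3}. Appendix A shows that the order in \eqref{1.7} is optimal. The letters $C$ and $c$ denote positive absolute constants, unless stated otherwise.

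\section{Reduction to a Scalar System}

The aim of this section is to give \eqref{1.6} a precise form. In Sections 2 and 3 we view $u$ as a column vector, write $\rho=\rho_u$, and assume that for some $\varepsilon\in(0,1/2)$,
\begin{equation}\label{2.1}
u\in C^1(\R;\R^N)\cap H^1(\R;\R^N),\quad \rho>0\ \text{in}\ \R,\quad \inte uu^Tdx\le(1-2\varepsilon)I.
\end{equation}
These restrictions are removed in Section 4. No constant will depend on $\varepsilon$.

\begin{prop}\label{prop2.1}
Assume \eqref{2.1}. Then there exist a positive function $a\in C^1(\R)$, a bounded function $\varphi\in C^1(\R)$ and a nonnegative function $\theta\in C(\R)$ such that
\begin{equation}\label{2.2}
\rho=\frac a\pi\sech\varphi,\qquad \inte\theta\rho^3dx\le\mathcal E(u),
\end{equation}
and
\begin{equation}\label{2.3}
|\varphi'-a|\le Ca\theta,\qquad |a'|\le Ca^2\big(\theta+\sqrt\theta\,\sech\varphi\big)\quad\text{in}\ \R.
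\end{equation}
\end{prop}

To prove Proposition \ref{prop2.1}, we introduce the symmetric matrix
\[
A(x):=\varepsilon I+\int_{-\infty}^xu(y)u(y)^Tdy,
\]
whose spectrum lies in $[\varepsilon,1-\varepsilon]$. Let $\nu_x$ be the probability measure on this interval defined by
\[
\int g\,d\nu_x=\frac{u(x)\cdot g\big(A(x)\big)u(x)}{\rho(x)}.
\]
At a given point $x$, we let $\lambda,\tilde\lambda,\mu$ be independent random variables with law $\nu_x$, and $\E$ denotes the expectation. Put
\[
S:=\frac{\lambda+\mu}2,\qquad \tilde S:=\frac{\tilde\lambda+\mu}2,\qquad q(s):=\pi\cot\pi s.
\]
For $r\in(0,1)$, define
\begin{equation}\label{2.4}
b(r):=\E\,q\Big(\frac{\lambda+r}2\Big),\qquad
\xi(r):=\E\,\frac{(\lambda-\tilde\lambda)^2}{\sin\frac{\pi(\lambda+r)}2\,\sin\frac{\pi(\tilde\lambda+r)}2}.
\end{equation}
The two remainders mentioned in the introduction are measured by
\begin{equation}\label{2.5}
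w:=u'-\frac12\rho\,b(A)u\qquad\text{and}\qquad \Xi:=\E\,\xi(\mu)=\E\,\frac{(\lambda-\tilde\lambda)^2}{\sin\pi S\,\sin\pi\tilde S}.
\end{equation}
Both are continuous in $x$. The next lemma is the computation of \cite[Section 1]{RS} with its remainder retained, and we include the proof for completeness.

\begin{lem}\label{lem2.2}
Under \eqref{2.1}, we have
\begin{equation}\label{2.6}
\inte\big(|w|^2+\rho^3\,\Xi\big)dx\le\mathcal E(u).
\end{equation}
\end{lem}

\noindent{\bf Proof.} Write $g[s,s']:=\frac{g(s)-g(s')}{s-s'}$, with $g[s,s]:=g'(s)$. Since $A'=uu^T$, every polynomial $g$ satisfies
\begin{equation}\label{2.7}
\big(u\cdot g(A)u\big)'=2u'\cdot g(A)u+\rho^2\,\E\,g[\lambda,\tilde\lambda].
\end{equation}
Set $F:=\frac14\rho^2\,\E\,q(S)$. Suppose for a moment that $q$ is replaced by a polynomial. Then $q(S)$ is symmetric in $\lambda,\mu$ and is a finite sum of products $g_1(\lambda)g_2(\mu)$. Applying \eqref{2.7} to each factor, we get
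\begin{equation}\label{2.8}
F'=\rho\,u'\cdot b(A)u+\frac14\rho^3\,\E\,q[S,\tilde S].
\end{equation}
By approximation in $C^1([\varepsilon,1-\varepsilon])$, the identity \eqref{2.8} also holds for $q(s)=\pi\cot\pi s$.

We have $|b(A)u|^2=\rho\,\E\,b(\mu)^2=\rho\,\E\,q(S)q(\tilde S)$. Completing the square therefore gives
\[
|u'|^2-\frac{\pi^2}4\rho^3-F'=|w|^2-\frac14\rho^3\,\E\Big(\pi^2+q(S)q(\tilde S)+q[S,\tilde S]\Big).
\]
Let $z:=\pi(S-\tilde S)=\frac\pi2(\lambda-\tilde\lambda)$. The addition formulas yield
\[
\pi^2+q(S)q(\tilde S)+q[S,\tilde S]=-\frac{\pi^2}{\sin\pi S\,\sin\pi\tilde S}\Big(\frac{\sin z}z-\cos z\Big).
\]
Since $|z|\le\pi/2$, we have $\frac{\sin z}z-\cos z\ge\frac{z^2}3-\frac{z^4}{30}\ge\frac{z^2}4$. As $\pi^4/64\ge1$, it follows that
\[
|u'|^2-\frac{\pi^2}4\rho^3-F'\ge|w|^2+\rho^3\,\Xi.
\]
Finally, $q$ is bounded on $[\varepsilon,1-\varepsilon]$ and $\rho(x)\to0$ as $|x|\to\infty$. Hence $F(\pm\infty)=0$, and integration proves \eqref{2.6}.\qed

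\vspace{0.15cm}
We now show that $\Xi$ controls the errors made in replacing $\nu_x$ by a point mass at its mean. This has to be done with the right weight near the poles of $q$. Denote
\[
\ell:=\E\,\lambda=\frac{u\cdot Au}{\rho}\in[\varepsilon,1-\varepsilon].
\]

\begin{lem}\label{lem2.3}
At every point of $\R$, we have
\begin{equation}\label{2.9}
\E(\lambda-\ell)^2\le\Xi,\qquad \big|\E\,(\lambda-\ell)b(\lambda)\big|\le\frac{\pi^2}4\,\Xi,
\end{equation}
and
\begin{equation}\label{2.10}
\big|\E\,b(\lambda)-q(\ell)\big|\le\frac{C\,\Xi}{\sin\pi\ell}.
\end{equation}
\end{lem}

\noindent{\bf Proof.} The first estimate of \eqref{2.9} holds because the sines in \eqref{2.5} are at most $1$. The second follows from
\[
\E\,(\lambda-\ell)b(\lambda)=\frac12\E\,(\lambda-\tilde\lambda)\big(q(S)-q(\tilde S)\big),\qquad
|q(S)-q(\tilde S)|\le\frac{\pi^2|\lambda-\tilde\lambda|}{2\sin\pi S\,\sin\pi\tilde S}.
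\]

To prove \eqref{2.10}, we first claim that for every $r\in(0,1)$,
\begin{equation}\label{2.11}
\Big|\E\,q\Big(\frac{\lambda+r}2\Big)-q\Big(\frac{\ell+r}2\Big)\Big|\le\frac{C\,\xi(r)}{\sin\pi\ell}.
\end{equation}
Let $X:=\frac{\lambda+r}2$, $\tilde X:=\frac{\tilde\lambda+r}2$ and $\bar X:=\E X=\frac{\ell+r}2$. We write
\[
q(s)=\frac1s-\frac1{1-s}+\psi(s),\qquad \psi\in C^\infty([0,1]),
\]
and estimate the three terms separately. By independence,
\[
\E\,\frac1X-\frac1{\bar X}=\frac1{2\bar X}\,\E\,\frac{(X-\tilde X)^2}{X\tilde X}.
\]
Since $\sin\pi X\le\pi X$ and $\bar X\ge\frac\ell2\ge\frac{\sin\pi\ell}{2\pi}$, this quantity lies between $0$ and $C\xi(r)/\sin\pi\ell$. The same argument applies to $1-X$. Moreover, Taylor's formula gives
\[
|\E\,\psi(X)-\psi(\bar X)|\le C\,\E(X-\bar X)^2\le C\xi(r).
\]
The claim \eqref{2.11} follows.

We now average \eqref{2.11} over $r$ with respect to $\nu_x$, and we also use \eqref{2.11} with $r=\ell$. This gives
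\[
\big|\E\,b(\lambda)-q(\ell)\big|\le\Big|\E\,q(S)-\E\,q\Big(\frac{\ell+\mu}2\Big)\Big|+\Big|\E\,q\Big(\frac{\ell+\mu}2\Big)-q(\ell)\Big|\le\frac{C\big(\Xi+\xi(\ell)\big)}{\sin\pi\ell}.
\]
The function $1/\sin\pi s$ is log-convex in $(0,1)$, so $\xi$ is convex by \eqref{2.4}. Jensen's inequality then yields $\xi(\ell)\le\E\,\xi(\mu)=\Xi$, which proves \eqref{2.10}.\qed

\vspace{0.15cm}
\noindent{\bf Proof of Proposition \ref{prop2.1}.} Define
\[
\theta:=\frac{|w|^2}{\rho^3}+\Xi,\qquad a:=\frac{\pi\rho}{\sin\pi\ell},\qquad \varphi:=\log\tan\frac{\pi\ell}2.
\]
Then $\varphi$ is bounded and $\sech\varphi=\sin\pi\ell$, so \eqref{2.2} follows from Lemma \ref{lem2.2}.

Differentiating $\rho\ell=u\cdot Au$ and using $2u'=\rho\,b(A)u+2w$, we obtain
\[
\rho\,\ell'=\rho^2+\rho^2\,\E\,(\lambda-\ell)b(\lambda)+2w\cdot(A-\ell)u.
\]
Here $|w|^2\le\rho^3\theta$, and $|(A-\ell)u|^2=\rho\,\E(\lambda-\ell)^2\le\rho\theta$ by \eqref{2.9}. Together with the second estimate of \eqref{2.9}, this gives
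\begin{equation}\label{2.12}
|\ell'-\rho|\le C\rho\theta.
\end{equation}
Since $\varphi'=\pi\ell'/\sin\pi\ell$, the first estimate of \eqref{2.3} follows.

Similarly, $\rho'=\rho^2\,\E\,b(\lambda)+2w\cdot u$, and therefore
\[
\frac{a'}a=\frac{\rho'}\rho-q(\ell)\ell'=\rho\big(\E\,b(\lambda)-q(\ell)\big)-q(\ell)(\ell'-\rho)+\frac{2w\cdot u}\rho.
\]
By \eqref{2.10} and \eqref{2.12}, the first two terms on the right are bounded by $C\rho\theta/\sin\pi\ell\le Ca\theta$. The last one is bounded by $2\rho\sqrt\theta=\frac2\pi a\sqrt\theta\,\sech\varphi$. This proves the second estimate of \eqref{2.3}.\qed

\section{Decomposition of the Density into Solitons}

In this section we derive \eqref{1.3} from Proposition \ref{prop2.1}. The orbitals play no further role.

\begin{prop}\label{prop3.1}
Assume \eqref{2.1}. Then there exist at most $CN$ solitons $\rho_j=\rho_{a_j,y_j}$ and disjoint intervals $I_j\supset[y_j-\frac1{3a_j},y_j+\frac1{3a_j}]$ for which \eqref{1.3} holds with $\mathcal E(u)$ in place of $\eta$.
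\end{prop}

We measure length in units of the local scale, and use
\[
s:=\int_0^xa(y)\,dy
\]
as a new variable. Since $a=\pi\rho\cosh\varphi$ is positive and integrable, $s$ ranges over a bounded open interval $\mathcal I$. Regard $a,\varphi,\theta$ as functions of $s$, and set $m:=\pi^{-3}a^2\sech^3\varphi$. Then Proposition \ref{prop2.1} becomes
\begin{equation}\label{3.1}
\rho^3dx=m\,ds,\qquad \int_{\mathcal I}\theta m\,ds\le\mathcal E(u),
\end{equation}
and
\begin{equation}\label{3.2}
\Big|\frac{d\varphi}{ds}-1\Big|\le C\theta,\qquad \Big|\frac{d\log a}{ds}\Big|\le C\big(\theta+\sqrt\theta\,\sech\varphi\big).
\end{equation}
The accumulated error is recorded by the nondecreasing function
\[
\Theta(s):=\int_0^s\theta(r)\,dr.
\]

\begin{lem}\label{lem3.2}
The function $\Theta$ maps $\mathcal I$ onto $\R$. If $s_0,s\in\mathcal I$ satisfy $|\Theta(s)-\Theta(s_0)|\le3$, then
\begin{equation}\label{3.3}
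\big|\varphi(s)-\varphi(s_0)-(s-s_0)\big|\le C,\qquad \Big|\log\frac{a(s)}{a(s_0)}\Big|\le C.
\end{equation}
\end{lem}

\noindent{\bf Proof.} At both ends of the bounded interval $\mathcal I$ we have $\log a\to-\infty$, because $\rho\to0$ and $\varphi$ is bounded. On the other hand, $|\frac{d}{ds}\log a|\le C(1+\theta)$ by \eqref{3.2}. Hence $\theta$ is not integrable near either end, which proves the first assertion.

The first estimate of \eqref{3.3} follows by integrating \eqref{3.2}. It holds at every point between $s_0$ and $s$, so the integral of $\sech^2\varphi$ between these points is at most $C$. The second estimate then follows from \eqref{3.2} and the Cauchy--Schwarz inequality.\qed

\vspace{0.15cm}
We choose a maximal, at most countable, family $\{s_j\}$ of zeros of $\varphi$ such that
\begin{equation}\label{3.4}
|\Theta(s_i)-\Theta(s_j)|\ge2\quad\text{for}\ \ i\ne j,
\end{equation}
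and we put $B_j:=\{s\in\mathcal I:|\Theta(s)-\Theta(s_j)|\le3\}$. The family may be empty. The next lemma shows that the density outside the sets $B_j$ is controlled by the energy.

\begin{lem}\label{lem3.3}
We have $\displaystyle\int_{\mathcal I\setminus\bigcup_jB_j}m\,ds\le C\,\mathcal E(u)$.
\end{lem}

\noindent{\bf Proof.} Let $s\notin\bigcup_jB_j$. By the maximality in \eqref{3.4}, the function $\varphi$ has no zero $r$ with $|\Theta(r)-\Theta(s)|\le1$.

Suppose that $\varphi(s)<0$, and choose $s^*>s$ with $\Theta(s^*)=\Theta(s)+1$. On $[s,s^*]$ we have $\varphi<0$, and hence $e^\varphi\le\sech\varphi\le2e^\varphi$. It then follows from \eqref{3.3} that
\[
m(s)\le Ce^{-3(r-s)}m(r)\quad\text{for}\ \ r\in[s,s^*].
\]
Multiplying by $\theta(r)$ and integrating over $[s,s^*]$, we get
\begin{equation}\label{3.5}
m(s)\le C\int_{\mathcal I}e^{-3|r-s|}\theta(r)m(r)\,dr.
\end{equation}
If $\varphi(s)>0$, the same argument to the left of $s$ gives \eqref{3.5}. We conclude by integrating \eqref{3.5} in $s$ and using \eqref{3.1}.\qed

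\vspace{0.15cm}
It remains to study $\rho$ near each $s_j$. Let $y_j$ be the value of $x$ corresponding to $s_j$, and set
\[
a_j:=a(s_j),\qquad \rho_j:=\rho_{a_j,y_j},\qquad \sigma_j:=a_j(x-y_j).
\]
The deviation from the soliton $\rho_j$ is measured by
\[
\Delta_j(s):=|\Theta(s)-\Theta(s_j)|+\Big|\log\frac{a(s)}{a_j}\Big|+|\varphi(s)-\sigma_j(s)|.
\]
Let $(s_j^-,s_j^+)$ be the largest interval containing $s_j$ on which $\Delta_j<1$. By Lemma \ref{lem3.2}, its endpoints belong to $\mathcal I$, so that $\Delta_j(s_j^\pm)=1$. By \eqref{3.4}, these intervals are disjoint. We denote by $I_j$ the corresponding interval in the variable $x$, and we put
\begin{equation}\label{3.6}
D_j:=\int_{s_j^-}^{s_j^+}\theta m\,ds,\qquad\text{so that}\qquad \sum_jD_j\le\mathcal E(u).
\end{equation}

\begin{lem}\label{lem3.4}
For every $j$, we have $|\log(\rho/\rho_j)|\le1$ in $I_j$,
\begin{equation}\label{3.7}
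a_j^2e^{-3|s_j^\pm-s_j|}\le CD_j,
\end{equation}
and
\begin{equation}\label{3.8}
\int_{I_j}\big|\rho^{3/2}-\rho_j^{3/2}\big|^2dx+\int_{B_j\setminus(s_j^-,s_j^+)}m\,ds+\int_{\R\setminus I_j}\rho_j^3\,dx\le CD_j.
\end{equation}
\end{lem}

\noindent{\bf Proof.} After a translation, we may assume that $s_j=0$. Since $\varphi(0)=0$, Lemma \ref{lem3.2} gives
\begin{equation}\label{3.9}
|\varphi(s)-s|\le C,\qquad c\,a_j^2e^{-3|s|}\le m(s)\le Ca_j^2e^{-3|s|}\quad\text{in}\ B_j.
\end{equation}

Let $0\le s\le s_j^+$. It follows from \eqref{3.2} and \eqref{3.9} that
\[
|\varphi(s)-s|\le C\int_0^s\theta\,dr,\qquad \Big|\log\frac{a(s)}{a_j}\Big|\le C\int_0^s\big(\theta+e^{-r}\sqrt\theta\big)dr.
\]
Moreover, $d\sigma_j/ds=a_j/a$, and $|1-a_j/a|\le2|\log(a/a_j)|$ as long as $\Delta_j\le1$. Integrating once more to estimate $|s-\sigma_j(s)|$, we obtain
\[
\Delta_j(s)\le C\int_0^s(1+s-r)\sqrt{\theta(r)}\,\big(\sqrt{\theta(r)}+e^{-r}\big)dr.
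\]
Since $\int_0^s\theta\,dr\le1$, the Cauchy--Schwarz inequality yields
\[
\Delta_j(s)^2\le C\int_0^s(1+s-r)^2\theta(r)\,dr.
\]
Multiplying by $a_j^2e^{-3s}$ and using \eqref{3.9}, we arrive at
\begin{equation}\label{3.10}
a_j^2e^{-3s}\Delta_j(s)^2\le C\int_0^se^{-(s-r)}\theta(r)m(r)\,dr.
\end{equation}
The analogous estimate holds for $s_j^-\le s\le0$. Taking $s=s_j^\pm$, where $\Delta_j=1$, proves \eqref{3.7}. Integrating in $s$ instead gives
\begin{equation}\label{3.11}
\int_{s_j^-}^{s_j^+}\Delta_j^2\,m\,ds\le CD_j.
\end{equation}

The function $\log\sech$ is $1$-Lipschitz, so $|\log(\rho/\rho_j)|\le\Delta_j\le1$ in $I_j$. Hence $|\rho^{3/2}-\rho_j^{3/2}|^2\le C\Delta_j^2\rho^3$ in $I_j$, and \eqref{3.11} bounds the first term of \eqref{3.8}. The second term is bounded by \eqref{3.7} and \eqref{3.9}. For the third, note that $|\sigma_j(s_j^\pm)-s_j^\pm|\le C$ by \eqref{3.9} and the definition of $\Delta_j$. Therefore
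\[
\int_{\R\setminus I_j}\rho_j^3\,dx\le Ca_j^2\sum_\pm e^{-3|\sigma_j(s_j^\pm)|}\le Ca_j^2\sum_\pm e^{-3|s_j^\pm|}\le CD_j,
\]
which completes the proof.\qed

\vspace{0.15cm}
\noindent{\bf Proof of Proposition \ref{prop3.1}.} Summing \eqref{3.8} over $j$ and using \eqref{3.6} and Lemma \ref{lem3.3}, we obtain \eqref{1.3} for the family $\{(\rho_j,I_j)\}$, with $\mathcal E(u)$ in place of $\eta$.

We next discard those $j$ for which $\min_\pm|s_j^\pm-s_j|<1$. For such an index, \eqref{3.7} gives
\[
\int_{I_j}\rho^3dx\le C\inte\rho_j^3\,dx\le Ca_j^2\le CD_j.
\]
Thus \eqref{1.3} remains valid after these indices are removed, with a larger absolute constant.

For a remaining index we have $a<3a_j$ in $I_j$ and $|s_j^\pm-s_j|\ge1$. Hence $I_j\supset[y_j-\frac1{3a_j},y_j+\frac1{3a_j}]$. Since $\rho\ge\rho_j/3$ in $I_j$, it follows that $\int_{I_j}\rho\,dx\ge c$. The intervals are disjoint and $\inte\rho\,dx\le N$, so at most $CN$ indices remain.\qed

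\section{Stability Estimates and Quantization of Blow-up}

In this section we first estimate the sum of the tails of the solitons, and then prove the main results in Subsection 4.1. The following lemma uses a standard duality argument with the Hardy--Littlewood maximal operator $M$.

\begin{lem}\label{lem4.1}
Let $\rho_j=\rho_{a_j,y_j}$ be finitely many solitons, and let $I_j\supset[y_j-\frac1{3a_j},y_j+\frac1{3a_j}]$ be disjoint bounded intervals. Then
\[
\inte\Big(\sum_j\rho_j\mathbf 1_{\R\setminus I_j}\Big)^3dx\le C\sum_j\int_{\R\setminus I_j}\rho_j^3\,dx.
\]
\end{lem}

\noindent{\bf Proof.} By symmetry, it is enough to consider the right tails. Let $z_j$ be the right endpoint of $I_j$. The intervals $K_j:=(z_j-\frac1{3a_j},z_j)\subset I_j$ are disjoint, and
\begin{equation}\label{4.1}
\rho_j(z_j)e^{-a_j(x-z_j)}\le\rho_j(x)\le2\rho_j(z_j)e^{-a_j(x-z_j)}\quad\text{for}\ \ x\ge z_j.
\end{equation}
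Let $0\le g\in L^{3/2}(\R)$. For every $x'\in K_j$, the upper bound in \eqref{4.1} gives
\[
\int_{z_j}^\infty\rho_j\,g\,dx\le C\rho_j(z_j)\inte e^{-a_j|x-x'|}g(x)\,dx\le C\rho_j(z_j)\,a_j^{-1}Mg(x').
\]
We average over $x'\in K_j$, sum over $j$, and use the boundedness of $M$ on $L^{3/2}(\R)$. This yields
\[
\sum_j\int_{z_j}^\infty\rho_j\,g\,dx\le C\inte\Big(\sum_j\rho_j(z_j)\mathbf 1_{K_j}\Big)Mg\,dx\le C\Big(\sum_j\frac{\rho_j(z_j)^3}{a_j}\Big)^{1/3}\|g\|_{3/2}.
\]
The lower bound in \eqref{4.1} shows that $\rho_j(z_j)^3/a_j\le3\int_{z_j}^\infty\rho_j^3\,dx$. The lemma follows by duality.\qed

\subsection{Proofs of Theorems \ref{thm1.1} and \ref{thm1.2} and Proposition \ref{prop1.3}}

We shall use the following elementary identity. Let $0\le R\in L^3(\R)$ and $V=\frac{3\pi^2}4R^2$, so that $LV^{3/2}=\frac{\pi^2}2R^3$. Then every $u\in\mathcal A_N$ satisfies
\begin{equation}\label{4.2}
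\sum_{i=1}^N\langle u_i,H_Vu_i\rangle+L\inte V^{3/2}dx=\mathcal E(u)+\frac{\pi^2}4\inte(\rho_u-R)^2(\rho_u+2R)\,dx.
\end{equation}
Moreover, for all numbers $\rho,R\ge0$,
\begin{equation}\label{4.3}
\frac49\big|\rho^{3/2}-R^{3/2}\big|^2\le(\rho-R)^2(\rho+2R)\le3\big|\rho^{3/2}-R^{3/2}\big|^2.
\end{equation}

\vspace{0.15cm}
\noindent{\bf Proof of Theorem \ref{thm1.1}.} $(i)$. The Gram matrix of $u$ is at most $I$ if and only if $\sum_i|\langle u_i,f\rangle|^2\le\|f\|_2^2$ for all $f\in L^2(\R)$. Applying this to real $f$, we see that $v:=(\operatorname{Re}u,\operatorname{Im}u)$ belongs to $\mathcal A_{2N}$. It has the same density and the same energy as $u$.

Choose smooth real functions $v_n\to v$ in $H^1$, and append to $v_n$ the component $n^{-1}\sech x$. After multiplication by suitable numbers tending to $1$, we obtain functions $u^{(n)}$ with $2N+1$ components which satisfy \eqref{2.1} and converge to $(v,0)$ in $H^1$. In particular,
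\[
\mathcal E(u^{(n)})\to\mathcal E(u),\qquad \rho_{u^{(n)}}^{3/2}\to\rho_u^{3/2}\ \ \text{in}\ L^2(\R).
\]
Lemma \ref{lem2.2} thus gives $\mathcal E(u)\ge0$, and so $\eta>0$. Fix $n$ so large that $\mathcal E(u^{(n)})\le\eta$ and $\|\rho_{u^{(n)}}^{3/2}-\rho_u^{3/2}\|_2^2\le\eta$. Applying Proposition \ref{prop3.1} to $u^{(n)}$, we obtain \eqref{1.3} by the triangle inequality.

To prove \eqref{1.4}, we write
\[
\rho_u-\sum_j\rho_j=\sum_j(\rho_u-\rho_j)\mathbf 1_{I_j}+\rho_u\mathbf 1_{\R\setminus\bigcup_jI_j}-\sum_j\rho_j\mathbf 1_{\R\setminus I_j}.
\]
Since $|\rho_u-\rho_j|^3\le|\rho_u^{3/2}-\rho_j^{3/2}|^2$, the estimate \eqref{1.4} follows from \eqref{1.3} and Lemma \ref{lem4.1}.

$(ii)$. Let $\varrho:=(\sum_j\rho_j^3)^{1/3}$, so that $W=\frac{3\pi^2}4\varrho^2$. We have $|\varrho^{3/2}-\rho_j^{3/2}|^2\le\sum_{i\ne j}\rho_i^3$ for every $j$. Hence \eqref{1.3} implies that
\begin{equation}\label{4.4}
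\inte\big|\rho_u^{3/2}-\varrho^{3/2}\big|^2dx\le C\eta.
\end{equation}
Let $(H_W)_\pm\ge0$ be the positive and negative parts of $H_W$. Since $\mathcal E\ge0$, the identity \eqref{4.2} applied to eigenfunctions gives $\Tr(H_W)_-\le L\inte W^{3/2}dx$. It then follows from \eqref{4.2}--\eqref{4.4} that
\begin{align*}
\big\||H_W|^{1/2}(P-P_W)\big\|^2_{\rm HS}&=\big\|(H_W)_+^{1/2}P\big\|_{\rm HS}^2+\big\|(H_W)_-^{1/2}(1-P)\big\|_{\rm HS}^2\\
&=\sum_{i=1}^N\langle u_i,H_Wu_i\rangle+\Tr(H_W)_-\\
&\le\mathcal E(u)+\frac{3\pi^2}4\inte\big|\rho_u^{3/2}-\varrho^{3/2}\big|^2dx\le C\eta.
\end{align*}
This proves \eqref{1.5}.\qed

\vspace{0.15cm}
\noindent{\bf Proof of Theorem \ref{thm1.2}.} If $H_V$ has no negative eigenvalue, then \eqref{1.7} follows by taking $W=0$. Otherwise, let $\eta>\mathcal D(V)$, and choose $N\ge1$ such that
\[
L\inte V^{3/2}dx-\sum_{i=1}^N|\lambda_i|<\eta.
\]
Let $u_1,\dots,u_N$ be corresponding orthonormal eigenfunctions, and write $V=\frac{3\pi^2}4R^2$ with $R\ge0$. Both terms on the right of \eqref{4.2} are nonnegative. Using \eqref{4.3}, we get
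\[
\mathcal E(u)<\eta,\qquad \inte\big|\rho_u^{3/2}-R^{3/2}\big|^2dx\le C\eta.
\]
Together with \eqref{4.4}, this gives $W\in\mathcal M$ such that $\inte|V^{3/4}-W^{3/4}|^2dx\le C\eta$. Letting $\eta\searrow\mathcal D(V)$ proves \eqref{1.7}.\qed

\vspace{0.15cm}
\noindent{\bf Proof of Proposition \ref{prop1.3}.} Let $E:=\mathcal E(u(t))$ be the conserved energy, and note that $u(t)\in\mathcal A_N$ for all $t$. We first show that $\rho_{u(t)}$ has a limit, by an argument of Banica \cite{Ban}.

Let $\chi$ be a bounded real Lipschitz function, and set $\mathcal J:=\operatorname{Im}\sum_i\bar u_i\partial_xu_i$. For every $\alpha\in\R$ we have $e^{\mathrm i\alpha\chi}u\in\mathcal A_N$, and hence
\[
0\le\mathcal E(e^{\mathrm i\alpha\chi}u)=E+2\alpha\inte\chi'\mathcal J\,dx+\alpha^2\inte(\chi')^2\rho_u\,dx.
\]
Since $\partial_t\rho_u=-2\partial_x\mathcal J$, it follows that
\begin{equation}\label{4.5}
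\Big|\frac d{dt}\inte\chi\rho_u\,dx\Big|=2\Big|\inte\chi'\mathcal J\,dx\Big|\le2\sqrt{EN}\,\|\chi'\|_\infty.
\end{equation}
Taking for $\chi$ a cut-off at infinity with small slope, we see that the measures $\rho_{u(t)}dx$, $0\le t<T$, are tight. By \eqref{4.5}, they converge weakly to a finite measure $\omega$ as $t\nearrow T$.

Let $t_n\nearrow T$. Applying Theorem \ref{thm1.1} with $\eta=E+1$ and passing to a subsequence, we obtain a fixed integer $k$ such that
\begin{equation}\label{4.6}
\rho_{u(t_n)}=\sum_{j=1}^k\rho_{a_{jn},y_{jn}}+r_n,\qquad \|r_n\|_3^3\le C(E+1).
\end{equation}
We may assume that for each $j$, the sequence $\{a_{jn}\}$ is either bounded or tends to infinity. The solitons of the first kind are bounded in $L^3(\R)$. Since $T<\infty$, we have $\|\partial_xu(t_n)\|_2\to\infty$, and so $\|\rho_{u(t_n)}\|_3\to\infty$ by the conservation of energy. Therefore at least one soliton is of the second kind.

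If $a_{jn}\to\infty$, then \eqref{4.6} and H\"older's inequality give
\[
\int_{|x-y_{jn}|\le1/a_{jn}}\rho_{u(t_n)}\,dx\ge c-C(E+1)^{1/3}a_{jn}^{-2/3}.
\]
By tightness, $\{y_{jn}\}$ is bounded. Along a further subsequence, $\rho_{a_{jn},y_{jn}}$ thus converges to a Dirac mass of weight one. All the other terms of \eqref{4.6} converge weakly in $L^3(\R)$ along a subsequence. Hence $\omega$ is a nonempty finite sum of unit Dirac masses plus a function $\rho^*\in L^3(\R)$. Since $\omega$ is a finite nonnegative measure, we also have $0\le\rho^*\in L^1(\R)$.\qed

\appendix
\section{Appendix}

In this appendix we show that the order of the remainder in Theorem \ref{thm1.2} is optimal. Denote
\[
d(V):=\inf_{W\in\mathcal M}\|V^{3/4}-W^{3/4}\|_2.
\]
Since $d(V)^2\le\inte V^{3/2}dx$, the inequality \eqref{A.1} below would be a strengthening of \eqref{1.7}.

\begin{lem}\label{lemA.1}
Let $0<\beta<1$. There is no $c>0$ such that
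\begin{equation}\label{A.1}
\mathcal D(V)\ge c\,d(V)^{2\beta}\Big(\inte V^{3/2}dx\Big)^{1-\beta}\quad\text{for all}\ \ 0\le V\in L^{3/2}(\R).
\end{equation}
\end{lem}

\noindent{\bf Proof.} The operator $H_{V_{1,0}}$ has the lowest eigenvalue $-1/4$, and $L\inte V_{1,0}^{3/2}dx=1/4$. Choose disjoint intervals $K_i\subset(2,\infty)$, centered at $y_i$, so long that the lowest Dirichlet eigenvalue of $H_{V_{1,y_i}}$ in $K_i$ is at most $-1/4+2^{-i-2}$. Set
\[
V_n:=\mathbf 1_{[-1,1]}+\sum_{i=1}^nV_{1,y_i}\mathbf 1_{K_i}.
\]
By the min-max principle, $\mathcal D(V_n)\le2L+1$, while $\inte V_n^{3/2}dx\to\infty$. If \eqref{A.1} holds, then $d(V_n)\to0$. Hence there exist $W_n\in\mathcal M$ such that
\begin{equation}\label{A.2}
\int_{|x|<1}W_n^{3/2}dx\to2,\qquad \int_{1<|x|<2}W_n^{3/2}dx\to0.
\end{equation}

By \eqref{A.2}, there is $a_0>0$ such that each potential $V_{a,y}$ occurring in $W_n$ satisfies either $a\le a_0$ or $|y|\ge3/2$. In the first case we use $|(\log V_{a,y})'|\le2a_0$, and in the second case we use the monotonicity of $V_{a,y}$ on each side of $y$. In both cases,
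\[
\int_{|x|<1}V_{a,y}^{3/2}dx\le C(a_0)\int_{1<|x|<2}V_{a,y}^{3/2}dx.
\]
Summing over the potentials which form $W_n$ contradicts \eqref{A.2}.\qed

\end{document}
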